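\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\VA}{\mathsf{VA}}
\newcommand{\Alg}{\mathsf{Alg}}
\newcommand{\SLI}{\mathsf{SLI}}
\newcommand{\Prio}{\mathsf{Prio}}
\newcommand{\fiCF}{\mathsf{fiCF}}
\newcommand{\CF}{\mathsf{CF}}
\newcommand{\Petri}{\mathsf{P}}
\newcommand{\SC}{\mathsf{SC}^{\pm}}
\newcommand{\LOGCFL}{\mathsf{LOGCFL}}
\newcommand{\Run}{\mathsf{Run}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\amp}{\operatorname{amp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hull}[1]{\langle #1\rangle}
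\newcommand{\mass}[1]{\lVert #1\rVert}
\newcommand{\ns}[1]{{}^{*}\!#1}

\begin{document}

\title[Linear-time acceptance]{Linear-Time Acceptance for Priority Counters and for Valence Automata over Graph Monoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zetzsche characterized the graph monoids that have a decidable emptiness problem for valence automata, among those that avoid pushdown Petri nets. We ask how much automata on the decidable side can compute with their silent transitions, and we find a wide gap. For each such graph monoid, either valence automata accept all recursively enumerable languages, or every valence automaton accepts in linear time and its language is in $\LOGCFL$.

The linear bound also holds for Reinhardt's priority multicounter machines and for Petri nets controlled by finite-index context-free grammars. In particular, priority multicounter machines accept only languages in $\mathsf{NL}$, and they do not accept the semi-Dyck language on two pairs of brackets, as Zetzsche expected.

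All of this follows from one closure theorem. We isolate a scaling property of sets of vectors that implies linear witnesses, and we prove that monotone transitive closure preserves it.
\end{abstract}

\maketitle

\section{Introduction}

If a storage mechanism has a decidable emptiness problem, then the languages accepted with it are recursive. This says little about how hard they can be. The difficulty lies in silent transitions. Between two input letters, an automaton with Petri net counters may build numbers whose size is a tower of exponentials in the input length. Our question is: \emph{Does a fixed automaton ever need such long computations?}

Valence automata over graph monoids let us pose this question for many mechanisms at once. Zetzsche~\cite{Z17} showed that an induced path or cycle on four vertices makes them Turing powerful. Among the \emph{PPN-free} graphs, which exclude pushdown Petri nets, he proved emptiness decidable in all other cases. His proof reduces to the priority multicounter machines of Reinhardt~\cite{Rei08}, also known as vector addition systems with nested zero tests. It extends to a class that includes the finite-index pushdown Petri nets of Atig and Ganty~\cite{AG11}.

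\subsection*{Contribution}
We show that in all these models, every accepted word has an accepting computation of linear length. For PPN-free graphs, the border of decidability is thus a border between all recursively enumerable languages and a subclass of $\LOGCFL$. We also confirm the expectation in~\cite{Z17} that priority multicounter machines do not subsume the decidable graph monoids.

Zero tests and nested grammars call for an induction in which whole computations of one level become single transitions of the next. We therefore study Petri nets with \emph{infinitely many} transitions, which need not form a semilinear set. A length bound is too weak a hypothesis for our induction, since shortened pieces must fit together exactly. Instead, we use a property that we call \emph{tameness}: a vector that is large compared with the input can be scaled down to every point of a suitable lattice near its ray. The main technical result is that a tame set of transitions has a tame set of runs.

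\subsection*{Related work}
Emptiness for pushdown Petri nets has been shown decidable by Guttenberg, Keskin, and Meyer~\cite{GKM25}. Anand, Schmitz, Sch\"utze, and Zetzsche~\cite{ASSZ24} showed that no graph without the two forbidden subgraphs is Turing powerful, but their method gives no complexity bound. For a fixed priority multicounter machine, the best published bound we know is the primitive recursive one of Guttenberg, Czerwi\'nski, and Lasota~\cite{GCL25}. For some graph monoids with semilinear Parikh images, silent transitions can be removed~\cite{Z13}, but this fails for partially blind counters~\cite{Gre78}. For fixed Petri nets without input, a linear bound on shortest runs was conjectured by Jecker; see~\cite{DHR23}. This is the special case of Theorem~\ref{thm:prio} without zero tests and input. Our subject is storage beyond Petri nets.

We use several known ideas. Describing nested zero tests by monotone transitive closure is due to Reinhardt~\cite{Rei08}, and \cite{GCL25} also argues by induction along it. The thresholds in Lemma~\ref{lem:reserve} follow Rackoff~\cite{Rac78}. Moving counters along a straight line is familiar from the iteration lemma for Petri nets~\cite{Lam92}. Tameness resembles the approximation of reachability sets by semilinear sets in~\cite{CJLO25}.

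Section~\ref{sec:results} states the results. Section~\ref{sec:tame} introduces tameness, Section~\ref{sec:nets} proves the closure theorem, and Section~\ref{sec:classes} applies it.

\section{Preliminaries}

For $X\subseteq Y$, the morphism $\pi_X\colon Y^*\to X^*$ erases the letters outside $X$. The Parikh map is $\Psi$. For a vector $z$, we write $|z|$ for its $1$-norm.

\subsection*{Valence automata and graph monoids}
A \emph{valence automaton} over a monoid is a finite automaton whose edges carry an input word and a monoid element. A run from the initial state to a final state accepts if its monoid elements multiply to $1$. The resulting language class is denoted $\VA(\cdot)$. An automaton \emph{accepts in linear time} if for some $C$, every accepted word $w$ has an accepting run with at most $C(|w|+1)$ edges.

Let $\Gamma$ be a finite undirected graph, possibly with loops, and let $\Gamma^-$ be $\Gamma$ without its loops. The \emph{graph monoid} $\M\Gamma$ has generators $a_v,\bar a_v$ for each vertex $v$. Its relations say that $a_v\bar a_v=1$ and that the generators of $u$ and $v$ commute whenever $u$ and $v$ are adjacent. An unlooped vertex yields the bicyclic monoid $\B$, a partially blind counter. A looped vertex yields $\Z$, a blind counter. The graph is \emph{PPN-free} if any two distinct neighbors of an unlooped vertex are adjacent. The class $\SC$ consists of the monoids obtained from some $\B^n$ by repeatedly taking free products with $\B$ and direct products with $\Z$.

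\subsection*{Priority multicounter machines}
Such a machine has finitely many states and counters $1,\dots,k$ over $\N$. An edge of \emph{level} $\ell\ge0$ reads a word, checks that the counters $1,\dots,\ell$ are zero, and adds a vector. Accepting runs start and end with all counters zero. The class of accepted languages is $\Prio$.

\subsection*{Language classes}
We use the notation of~\cite{Z17}. The Petri net languages form $\Petri$, the context-free languages of index $k$ form $\CF_k$, and $\fiCF=\bigcup_k\CF_k$. Here $\CF_0$ is the class of regular languages. The class $\fiCF\sqcap\Petri$ consists of the morphic images of intersections of a language in $\fiCF$ with one in $\Petri$. The class $\Alg(\mathcal C)$ is generated by context-free grammars whose right-hand sides are languages in $\mathcal C$. The class $\SLI(\mathcal C)$ consists of the morphic images of the languages $K\cap\Psi^{-1}(S)$ with $K\in\mathcal C$ and $S$ semilinear. The classes $\Prio$, $\fiCF$, and $\fiCF\sqcap\Petri$ are full trios, and both operators preserve full trios. We need the following facts from~\cite{Z17}.
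\begin{enumerate}[label=(Z\arabic*)]
\item\label{z1} If $\Gamma^-$ has an induced $\mathsf{C4}$ or $\mathsf{P4}$, then $\VA(\M\Gamma)$ is the class $\mathsf{RE}$ of recursively enumerable languages (Theorem~3.1).
\item\label{z2} If $\Gamma$ is PPN-free and $\Gamma^-$ has no such subgraph, then $\VA(\M\Gamma)\subseteq\VA(\SC)$ (Theorem~3.3 and Proposition~3.5).
\item\label{z3} $\VA(\SC)$ is the closure of $\Petri$ under $\Alg$ and $\SLI$ (Proposition~7.3).
\item\label{z4} Each language in $\CF_{k+1}$ arises from a linear context-free language by substituting languages in $\CF_k$ for its letters (Proposition~7.5).
\end{enumerate}

\section{Results}\label{sec:results}

\begin{thm}\label{thm:gap}
For a PPN-free graph $\Gamma$, the following are equivalent:
\begin{enumerate}
\item $\Gamma^-$ has no induced $\mathsf{C4}$ or $\mathsf{P4}$.
\item Every valence automaton over $\M\Gamma$ accepts in linear time.
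\item $\VA(\M\Gamma)\subseteq\LOGCFL$.
\item $\VA(\M\Gamma)\ne\mathsf{RE}$.
\end{enumerate}
\end{thm}

In particular, these languages are decidable in polynomial time and context-sensitive. If $\Gamma$ has two non-adjacent vertices, then $\VA(\M\Gamma)$ contains all context-free languages, so the bound $\LOGCFL$ is optimal.

\begin{thm}\label{thm:prio}
For every priority multicounter machine there is a constant $C$ such that if some run from $(p,x)$ to $(q,y)$ reads $w$, then one of length at most $C(|w|+|x|+|y|+1)$ does.
\end{thm}

\begin{cor}\label{cor:prio}
We have $\Prio\subseteq\mathsf{NL}$. For each fixed priority multicounter machine, reachability between configurations given in binary is in $\mathsf{PSPACE}$. The semi-Dyck language $D_2^*$ is not in $\Prio$, and hence $\VA(\SC)\not\subseteq\Prio$.
\end{cor}

The $\mathsf{PSPACE}$ bound is tight by~\cite{DHR23}. Both theorems come from the following statement. Let $\mathsf H$ be the closure of $\Prio\cup(\fiCF\sqcap\Petri)$ under $\Alg$ and $\SLI$. It contains every class for which \cite{Z17} proves emptiness decidable.

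\begin{thm}\label{thm:H}
Let $K\subseteq Y^*$ belong to $\mathsf H$ and let $X\subseteq Y$. There is a constant $C$ such that each $w\in\pi_X(K)$ equals $\pi_X(u)$ for some $u\in K$ with $|u|\le C(|w|+1)$.
\end{thm}

\section{Tame families}\label{sec:tame}

We have to compare quantities of many different magnitudes. We therefore work in an ultrapower by a non-principal ultrafilter on $\N$, and we use transfer, overspill, countable saturation, and Loeb measure~\cite{Gol98}. The numbers $\varepsilon,\theta,\delta,\eta,\rho,\omega$ and all constants are standard and positive. We write $v=O(s)$ if $|v|/s$ is finite, $v=o(s)$ if it is infinitesimal, and $v=\Theta(s)$ if it is finite but not infinitesimal. The \emph{direction} of $z\ne0$ is $\hat z=\st(z/|z|)$.

\subsection*{Lattices}
A subspace of $\R^D$ is \emph{rational} if it has a rational basis. The smallest one containing $p$ is $\hull p$. Note that $A\hull p=\hull{Ap}$ for rational matrices $A$. Let $\D$ be the set of hyperintegers divisible by all standard positive integers. For a rational subspace $L$, put $\D(L)=\D^D\cap\ns L$, and write $z\equiv_Lz'$ if $z-z'\in\D(L)$. Since $\D$ is a $\mathbb Q$-vector space containing all infinite factorials, we have:
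\begin{enumerate}[label=(D\arabic*)]
\item\label{d1} For rational $A$, every $v\in\D(AL)$ has a preimage in $\D(L)$ of norm at most a constant times $|v|$. In particular, vectors in $\D(L+L')$ split into summands in $\D(L)$ and $\D(L')$ with such bounds.
\item\label{d2} For infinite $s$, every vector of $\ns L$ is within $o(s)$ of $\D(L)$.
\end{enumerate}
For an internal hyperfinite family of sets $(D_i)$, we also have:
\begin{enumerate}[label=(D\arabic*),start=3]
\item\label{d3} If each $D_i$ meets $\D(L)$, then so does $\sum_iD_i$.
\item\label{d4} Let $c_i\in\ns L$ and infinite $r_i$ be given internally. If each $D_i$ contains all $v\in\D(L)$ with $|v-c_i|\le r_i$, then $\sum_iD_i$ contains all $v\in\D(L)$ with $|v-\sum_ic_i|\le\frac12\sum_ir_i$.
\end{enumerate}
For \ref{d3}, overspill gives elements divisible by a common infinite factorial. For \ref{d4}, saturation gives a standard $m$ such that the hypothesis holds with $m\cdot\ns{(L\cap\Z^D)}$ in place of $\D(L)$. Distribute $v-\sum_ic_i$ in proportion to the $r_i$ and round the partial sums to this lattice.

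\subsection*{Tameness}
A \emph{family} is a standard set $F$ of pairs $(w,z)$, where $z\in\N^D$ and $w$ is a \emph{label} with a weight $|w|\in\N$. Typically, $w$ is an input word and $z$ counts the transitions of a run. Put $F_w=\{z\mid(w,z)\in F\}$.

An infinite vector $z$ \emph{contracts} in an internal set $Z\ni z$ if there is an $\varepsilon$ such that for all $\theta<\varepsilon$,
\[ t\equiv_{\hull{\hat z}}z\quad\text{and}\quad|t-\theta z|\le\varepsilon\theta|z|\qquad\text{imply}\qquad t\in Z. \]
The family $F$ is \emph{tame} if $z$ contracts in $\ns F_w$ whenever $(w,z)\in\ns F$ and $|w|+1=o(|z|)$. Finite families are tame, and so is $\N^D$ with a fixed label.

\begin{lem}\label{lem:sum}
Let $s$ be infinite and let $z_i\in Z_i$ be finitely many vectors of norm $O(s)$, each of which is $o(s)$ or contracts in $Z_i$. Put $z=\sum_iz_i$ and $L=\sum_i\hull{\st(z_i/s)}$. There is an $\varepsilon$ such that for $\theta<\varepsilon$, the set $\sum_iZ_i$ contains all $t\equiv_Lz$ with $|t-\theta z|\le\varepsilon\theta s$.
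\end{lem}
\begin{proof}
Let $L_i=\hull{\st(z_i/s)}$. By \ref{d2}, choose $t_i\equiv_{L_i}z_i$ with $t_i=\theta z_i+o(s)$. Then $t-\sum_it_i$ lies in $\D(L)$ and has norm at most $2\varepsilon\theta s$. Split it by \ref{d1} and add the summands to the $t_i$.
\end{proof}

\begin{lem}\label{lem:linear}
Let $F$ be tame and $A$ an integer matrix. There is a $C$ such that for all $(w,z)\in F$ and $m\ge1$, some $t\in F_w$ satisfies
\[ At=Az,\qquad t\equiv z\pmod m,\qquad|t|\le C(|w|+|Az|+m). \]
\end{lem}
\begin{proof}
Otherwise, there is a nonstandard instance whose smallest admissible vector $t$ satisfies $|w|+|At|+m=o(|t|)$. Then $A\hat t=0$, so $A$ vanishes on $\hull{\hat t}$. Since $m=o(|t|)$, there is for each $\theta$ a vector $t'\in t+m\D(\hull{\hat t})$ with $t'=\theta t+o(|t|)$. For small $\theta$ it is in $\ns F_w$, contradicting minimality.
\end{proof}

\begin{lem}\label{lem:closure}
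Tameness is preserved by finite unions, by products (adding the weights of labels), by integer linear maps with non-negative values on the family, and by intersection with semilinear sets. It is also preserved by relabeling along a partial map $f$ with $|w|\le C(|f(w)|+1)$.
\end{lem}
\begin{proof}
Unions and relabelings are immediate, and products follow from Lemma~\ref{lem:sum}. Consider an image $(w,Az)$ with $|w|+1=o(|Az|)$. By Lemma~\ref{lem:linear}, we may assume $z=\Theta(|Az|)$. Given a target near $\theta Az$, take $t\equiv_{\hull{\hat z}}z$ with $t=\theta z+o(|z|)$ and lift the remaining error by \ref{d1}. Next, if an infinite $z$ satisfies a standard equation $Az=b$, then $A$ vanishes on $\hull{\hat z}$, so contraction preserves the equation. Semilinear constraints are obtained from products with $\N^k$, equations, projections, and unions.
\end{proof}

\section{Monotone transitive closure}\label{sec:nets}

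Assume that the labels form a monoid, that weights are additive, and that only the identity has weight $0$. A \emph{net} of dimension $d$ is a family $F$ whose vectors have the form $z=(z^-,z^+,z')$ with $z^-,z^+\in\N^d$. Put $\Delta z=z^+-z^-$. The \emph{transition} $(w,z)\in F$ leads from every configuration $x\ge z^-$ to $x+\Delta z$. The label of a run is the product of the labels of its transitions, and its \emph{vector} is the sum of their vectors. Let $\Run(F)$ consist of all $(w,(x,y,z))$ such that some run from $x$ to $y$ has label $w$ and vector $z$.

\begin{thm}\label{thm:nets}
If a net $F$ is tame, then so is $\Run(F)$.
\end{thm}

The proof is by induction on $d$ and occupies this section. We split a long run into parts according to the magnitude of its counters. Where the counters are large, we set aside a reserve in some of them, so that the induction hypothesis may ignore those. We then contract each part and add up the results.

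\subsection{The setting}
For $I\subseteq\{1,\dots,d\}$, an \emph{$I$-run} is a sequence of transitions that becomes a run when the counters in $I$ are deleted. By induction, the family $\Run_I$ of $I$-runs is tame for $I\ne\emptyset$. It records the full vector $z$, and the endpoints outside $I$. An $I$-run with vector $z$ is a true run if the counters in $I$ start with at least $|z|$.

By adding a coordinate with value $1$, we may assume that no transition has vector $0$. It suffices to treat runs from $0$ to $0$. Indeed, we can add transitions that load or unload an arbitrary configuration, record it in new coordinates, and carry new labels. We then keep the labels with one load and one unload. These two transitions can always be moved to the ends of the run.

So fix a nonstandard run from $0$ to $0$ with label $w$ and vector $z$, where $M=|z|$ and $|w|+1=o(M)$. Its configurations are $x_0,x_1,\dots$, and their indices are called \emph{cuts}. \emph{Step} $i$ leads from $x_{i-1}$ to $x_i$ and has vector $z_i$. A \emph{window} $W=[a,b]$ consists of the steps between two cuts. It has a label $w(W)$, a vector $z(W)$, a \emph{mass} $\mass W=|z(W)|$, and an \emph{amplitude} $\amp W=\max_{a\le c\le b}|x_c|$. Let $Z(W)$ be the set of vectors of runs from $x_a$ to $x_b$ with label $w(W)$. Define $Z_I(W)$ likewise for $I$-runs, prescribing the endpoints only outside $I$.

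A \emph{deletion} in a set $E$ of steps is a sum $\sum_j(z(W_j)-t_j)$ over an internal family of disjoint windows $W_j\subseteq E$, where $t_j\in Z(W_j)$. For infinite $s$ and real $p\neq0$, we say that $(E,s,p)$ \emph{contracts} if for some $\varepsilon$ and all $\theta<\varepsilon$, every $v\in\D(\hull p)$ with $|v-(1-\theta)sp|\le\varepsilon\theta s$ is a deletion in $E$. We must show this for the set of all steps, with $s=M$ and $p=\hat z$.

Let $\mu$ be the Loeb measure on steps given by the weights $|z_i|/M$. Recall that a finite family of intervals has a subfamily with the same union that splits into two families of disjoint intervals. Hence the windows with $|w(W)|\ge\eta\mass W$ cover a mass of at most $2|w|/\eta=o(M)$. So almost every step is \emph{clean}: all windows $W$ containing it satisfy $|w(W)|=o(\mass W)$.

Two cuts $a\le b$ are \emph{linked} if $s=|x_a|$ is infinite, $\mass{[a,b]}=O(s)$, and $x_c=\Theta(s)$ for $a\le c\le b$. The equivalence classes are called \emph{chains}, and we call $s$ the \emph{scale} of the chain. It is determined up to finite factors. A window is \emph{inside} a chain if all its cuts belong to it. With $r_i=1+\max(|x_{i-1}|,|x_i|)$, each step is of one of three kinds:
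\begin{itemize}
\item It is \emph{finite} if $r_i$ and $z_i$ are finite.
\item It is \emph{heavy} if $r_i=o(|z_i|)$.
\item Otherwise $r_i$ is infinite and $z_i=O(r_i)$. The step then \emph{belongs} to the chain of its endpoint of larger norm.
\end{itemize}
We discard the chains without a clean step. In the others, every window has a label of weight $o(s)$. A chain is \emph{closed on the right} if some cut with configuration $o(s)$ lies within mass $O(s)$ to the right of one of its cuts. Otherwise it is \emph{open on the right}. The same terms apply on the left. Every statement below has a mirror image, obtained by reversing the net.

The \emph{type} of an interval of cuts in a chain is the pair $(L,J)$ defined as follows. The space $L$ is the smallest rational subspace containing $\st(z(W)/s)$ for all windows $W$ in the interval. The set $J\neq\emptyset$ consists of the counters that are $\Theta(s)$ at one of its cuts. An \emph{$(L,J)$-window} is a window in an interval of type $(L,J)$. For such a window $W$, the label and the counters outside $J$ are $o(s)$. Tameness of $\Run_J$ therefore gives:
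\begin{equation}\label{eq:IH}
\text{every $t\in Z_J(W)$ with $t=\Theta(s)$ contracts in $Z_J(W)$.}
\end{equation}
A chain is a countable union of windows that depend internally on any of its steps. Hence the sets of steps used below arise from internal sets by countable Boolean operations and are measurable.

\subsection{Steering}
The constants in this subsection depend only on $F$, $L$, and $J$. We take $\min(x,\sigma)$ entrywise.

\begin{lem}\label{lem:short}
There is a $C_1\ge1$ with the following property. Let $W=[a,b]$, where $I\ne\emptyset$ or $W$ is one step. Let an infinite $\sigma$ bound $|w(W)|$, $\dist(z(W),\ns L)$, and the entries of $x_a$ outside $I$. Then some $I$-run from $x_a$ with label $w(W)$ has a vector $t\equiv_Lz(W)$ with $|t|\le C_1\sigma$ and ends in a configuration $y$ with $\min(y,\sigma)=\min(x_b,\sigma)$ outside $I$. If $|x_b-x_a|\le\sigma$, we can also have $\Delta t=\Delta z(W)$.
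\end{lem}
\begin{proof}
Both $\Run_I$ for $I\ne\emptyset$ and the family of one-step runs are tame. Add a coordinate for $\lceil\sigma\rceil$, and require it to be a lower bound for those final entries that are at least $\sigma$ in $x_b$. Apply Lemma~\ref{lem:linear} with an infinite factorial $m\le\sigma$. Preserve the new coordinate, the initial entries, the remaining final entries, the vector modulo $L$, and, for the last claim, its image under $\Delta$. Only finitely many families and matrices arise.
\end{proof}

Put $\kappa=1/(2C_1)$.

\begin{lem}\label{lem:amp}
There is a $C_2$ such that each $(L,J)$-window $W$ has some $t\in Z(W)$ with $t\equiv_Lz(W)$ and $|t|\le C_2\amp W$.
\end{lem}
\begin{proof}
Suppose $[a,b]\subseteq W$ and $|x_b-x_a|\le\kappa^dh$, where $h$ is the largest entry of $x_a$. For some $0\le k<d$, no entry of $x_a$ lies in $[\kappa^{k+1}h,\kappa^kh)$. Let $I$ consist of the counters whose entry is at least $\kappa^kh$. Lemma~\ref{lem:short} with $\sigma=2\kappa^{k+1}h$ gives an $I$-run with the original effect and mass at most $\kappa^kh$. It is a true run.

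For each $j$, divide the configurations with largest entry in $[2^j,2^{j+1})$ into boundedly many cells of diameter at most $\kappa^d2^j$. Traverse $W$ by alternately jumping to the last cut in the current cell and taking one step. No cell is used twice. Shorten the jumps as above and the steps by Lemma~\ref{lem:short}, keeping all endpoints. Each piece now has mass bounded by a constant times the norms of its endpoints. These form a geometric sum.
\end{proof}

A window \emph{reaches} $\sigma$ if every counter in $J$ is at least $\sigma$ at one of its cuts.

\begin{lem}\label{lem:reserve}
There are $c_3,C_3$ with the following property. Let the $(L,J)$-window $W=[a,b]$ reach $\sigma=\Theta(s)$, and let $\min(x,\sigma)=\min(x_a,\sigma)$. Then some run from $x$ with label $w(W)$ has a vector $t\equiv_Lz(W)$ with $|t|\le C_3\sigma$ and ends in a configuration that is at least $c_3\sigma$ on $J$ and equals $x_b$ outside $J$.
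\end{lem}
\begin{proof}
Let $a_0$ be the first cut of $W$ with an entry at least $\sigma$, and let $I_0$ be the set of such counters. If $a_0>a$, shorten $[a,a_0-1]$ by Lemma~\ref{lem:amp} and step $a_0$ by Lemma~\ref{lem:short}. Put $\sigma_k=\kappa^k\sigma$. We maintain that at the cut $a_k$, the new run is at least $\sigma_k$ on $I_k$ and agrees with the old run outside $I_k$.

If $I_k\ne J$, let $a_{k+1}\ge a_k$ be the first cut at which a counter outside $I_k$ is at least $\sigma_{k+1}$. It exists because the counters in $J\setminus I_k$ have not yet reached $\sigma$. Add all such counters to get $I_{k+1}\subseteq J$. If $a_{k+1}>a_k$, apply Lemma~\ref{lem:short} to $[a_k,a_{k+1}]$ with $I_k$ and $\sigma_{k+1}$. The resulting mass is at most $\sigma_k/2$, so we get a true run and keep the invariant. Once $I_k=J$, treat $[a_k,b]$ in the same way.
\end{proof}

Let $g\in L$ and $\sigma=\Theta(s)$. An $(L,J)$-window $V$ is a \emph{$(g,\rho)$-stage at scale $\sigma$} if $Z_J(V)$ contains all $t\equiv_Lz(V)$ with $|t-\sigma g|\le\rho\sigma$. The point of the next lemma is that $C_4$ does not depend on the number of stages.

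\begin{lem}\label{lem:steer}
There are $c_4,C_4$ with the following property. Let $N$ be standard and $\rho\le|g|\le c_4$. Suppose the $(L,J)$-window $W=[a,b]$ has a prefix and a suffix that reach $\sigma$, and between them $N$ disjoint $(g,\rho)$-stages at scale $\sigma$. Let
\[ t\equiv_Lz(W),\qquad|t-N\sigma g|\le(N\rho-C_4)\sigma,\qquad\min(x_a+\Delta t,\sigma)=\min(x_b,\sigma). \]
Then some run from $x_a$ has label $w(W)$ and vector $t$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:reserve} and its mirror image, replace the prefix by a run from $x_a$ to some $y$, and the suffix by a run from some $y'$ to $x_a+\Delta t$. Both $y$ and $y'$ are at least $c_3\sigma$ on $J$. By Lemma~\ref{lem:short}, replace the gaps next to the stages by $J$-runs of mass $o(s)$.

The part $t'$ of $t$ still to be realized is congruent to the sum of the vectors of the stages $V_k$. If $C_4=2C_3+1$, it is within $(N\rho-\frac12)\sigma$ of $N\sigma g$. By \ref{d2}, write $t'=\sum_kt_k$ with $t_k\equiv_Lz(V_k)$ and $t_k=t'/N+o(s)$. Then $t_k\in Z_J(V_k)$. Between these pieces, the counters in $J$ are within $o(s)$ of the segment from $y$ to $y'$. With $c_4=c_3/4$, each piece has mass at most $c_3\sigma/2$. So all pieces are true runs.
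\end{proof}

\subsection{Closed chains}
Consider a chain that is closed on the left. If it has a first cut, then a step of mass $O(s)$ enters it from a configuration that is $o(s)$. Otherwise, $\st(x_c/s)$ tends to $0$ as the cut $c$ moves to the left end. Indeed, it converges because the mass is bounded. If the limit were not $0$, then for large $k$ the last preceding cut of norm below $s/k$ would be followed by a first cut. The cuts at which the norm last rises to $s/k$ form a sequence tending to the left end.

Assume that there is no first cut. The types of ever shorter initial segments decrease and so stabilize, say at $(L,J)$. Write $p(W)=\st(z(W)/s)$. Consider sequences of windows $W_k$ tending to the left end, together with vectors $t_k\in Z_J(W_k)$ such that $t_k\equiv_Lz(W_k)$ and $t_k=\Theta(s)$. Let $Q\subseteq L$ be the set of all limits of directions $\hat t_k$, and let $\mathcal Q$ be the closed convex cone it generates.

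\begin{lem}\label{lem:limit}
For every window $W$ sufficiently far to the left, $\mathcal Q$ contains a neighborhood of $p(W)$ in $\hull{p(W)}$.
\end{lem}
\begin{proof}
We first show that $\mathcal Q$ contains a neighborhood of each $q\in Q$ in $\hull q$. Let $\hat t_k\to q$ as above and fix an infinite factorial $H=o(s)$. Take a rational $u\in\hull q\setminus\mathcal Q$ and a rational $\theta$. Since $\mathcal Q$ is closed, there is a $\delta$ such that for all large $k$, no $t\in Z_J(W_k)$ satisfies
\[ t-t_k\in H\cdot\ns{(\hull q\cap\Z^D)}\quad\text{and}\quad\bigl|t-\theta|t_k|u\bigr|\le\delta\theta|t_k|. \]
Extend the sequence internally. By saturation, some infinite $k$ has all these countably many properties, has $\hat t_k=q$, and is such that $H$, the label, and the endpoints outside $J$ are $o(|t_k|)$. Then $t_k$ contracts in $Z_J(W_k)$. So $u$ cannot be close to $q$.

Now suppose that windows $W_k$ tending to the left end violate the lemma, and put $p_k=p(W_k)$. Passing to subsequences, we construct rational subspaces $0=L_0\subsetneq L_1\subsetneq\cdots\subseteq L$ without end, which is absurd. With $L_i$ come vectors $t_k\in Z_J(W_k)$, $t_k\equiv_{L_i}z(W_k)$, such that $u_k=\st(t_k/s)$ satisfies:
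\begin{enumerate}[label=(\alph*)]
\item $|u_k|\le C\dist(u_k,L_i)$, with $C$ independent of $k$;
\item $\mathcal Q$ contains a ball of $L_i$ around $p_k-u_k$ of radius $R_k>0$, and $|u_k|/R_k\to0$.
\end{enumerate}
For $L_0$, take $t_k=z(W_k)$. Given the data for $L_i$, no $u_k$ is $0$, since otherwise $W_k$ would satisfy the lemma by (b). So assume $u_k/|u_k|\to q\in Q$. By (a) we have $q\notin L_i$. Put $L_{i+1}=L_i+\hull q$. Lemma~\ref{lem:linear} for $\Run_J$ gives $t'_k\equiv_{L_{i+1}}t_k$ in $Z_J(W_k)$ such that $u'_k=\st(t'_k/s)$ has norm at most a constant times $\dist(u_k,L_{i+1})$. This proves (a) and shows $|u'_k|/|u_k|\to0$.

Let $e\in L_{i+1}$ with $|e|\le\eta|u_k|$. Split $u_k-u'_k-|u_k|q+e$ into $e_1\in L_i$ and $e_2\in\hull q$ by a fixed linear map. For small $\eta$ and large $k$, both brackets in
\[ p_k-u'_k+e=(p_k-u_k+e_1)+(|u_k|q+e_2) \]
lie in $\mathcal Q$, by (b) and by the first paragraph. This proves (b) with radius $\eta|u_k|$.
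\end{proof}

\begin{lem}\label{lem:tail}
Let the cut $a$ be sufficiently far to the left, and let $y$ be the limit of $p([c,a])$ as $c$ moves to the left end. There is an $\varepsilon$ such that for all $\theta<\varepsilon$ and all $v\in\D(\hull y)$ with $|v-(1-\theta)sy|\le\varepsilon\theta s$, there are a cut $c$ of the chain and a run from $x_c$ to $x_a-\Delta v$ with label $w([c,a])$ and vector $z([c,a])-v$.
\end{lem}
\begin{proof}
There are finitely many disjoint windows $W$ before $a$ whose spaces $\hull{p(W)}$ span $L$. By Lemma~\ref{lem:limit}, $y$ is therefore interior to $\mathcal Q$ in $L$. So $y$ is a positive combination of some $q_1,\dots,q_r\in Q$ that span $L$. Choose $\rho\le|y|$ such that all vectors of $L$ within $2\rho$ of $y$ are positive combinations of the $q_i$, even after the $q_i$ are slightly perturbed in $L$.

Arbitrarily far to the left, we find a window $V$ containing $r$ disjoint windows with vectors $t_i$, as in the definition of $Q$, whose directions are such perturbations. By \eqref{eq:IH}, we can contract each $t_i$ by any small factor, and by Lemma~\ref{lem:short} we can shorten the gaps to mass $o(s)$. Errors in $\D(L)$ of norm $o(s)$ are absorbed by \ref{d1}. Hence $V$ is a $(y,\rho)$-stage at scale $\eta s$ for every sufficiently small $\eta$.

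Note that $\Delta y=\st(x_a/s)$. Choose $\gamma>0$ below $\rho/(2C_4)$ and below half of each positive entry of $\Delta y$. Choose $N\ge|y|/(\gamma c_4)$. Fix $N$ disjoint windows $V$ as above, placed so that every counter in $J$ is $\Theta(s)$ somewhere between them and $a$. For small $\theta$, they are $(\frac{y}{N\gamma},\frac{\rho}{N\gamma})$-stages at scale $\sigma=\gamma\theta s$, and the chain reaches $\sigma$ both before them and between them and $a$. Take $c$ so far to the left that $[c,a]$ includes all this and $|y-p([c,a])|\le\varepsilon\theta$.

For small $\varepsilon$, the vector $t=z([c,a])-v$ is within $\rho\theta s/2$ of $\theta sy$. The vector $\Delta v$ vanishes outside the support of $\Delta y$. On that support, both $x_a$ and $x_a-\Delta v$ are at least $\sigma$. So Lemma~\ref{lem:steer} applies.
\end{proof}

\begin{prop}\label{prop:closed}
Let $E$ be the set of steps of a chain closed on both sides, and let $p$ be the supremum of $\st(z(W)/s)$ over the windows $W\subseteq E$. Then $(E,s,p)$ contracts.
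\end{prop}
\begin{proof}
If the chain has no first cut, take $a$ and $y^-=y$ from Lemma~\ref{lem:tail}. Otherwise let $a$ be the cut before the first one and put $y^-=0$. Choose $b\ge a$ and $y^+$ symmetrically.

Divide $[a,b]$ greedily into finitely many pieces, each either a single step or a window whose mass is at most the initial value of some counter $i$. The runs of the latter kind form a tame family, namely $\Run_{\{i\}}$ with linear constraints. By Lemma~\ref{lem:closure}, the runs made of such pieces in a fixed pattern form a tame family. So $(x_a,x_b,z([a,b]))$ contracts among the triples of runs with label $w([a,b])$.

Put $P=(y^-,\st(x_a/s),\st(x_b/s),p([a,b]),y^+)$. The sum of the first and the last two components maps $P$ to $p$. By \ref{d1} and \ref{d2}, each $v\in\D(\hull p)$ within $\varepsilon\theta s$ of $(1-\theta)sp$ lifts to a tuple $(v^-,v_a,v_b,v^0,v^+)\in\D(\hull P)$ within a constant times $\varepsilon\theta s$ of $(1-\theta)sP$. The equations $v_a=\Delta v^-$ and $v_b=-\Delta v^+$ hold for $P$, hence on $\hull P$. So the contracted middle part and the runs from Lemma~\ref{lem:tail} fit together.
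\end{proof}

\subsection{Open chains}

\begin{lem}\label{lem:long}
For almost every step $i$ of a chain open on the right and for every $\omega$, some window $W=[i,b]$ inside the chain satisfies $\mass W\ge\omega\amp W$.
\end{lem}
\begin{proof}
Openness implies that the cut $i$ is in the chain. If the chain has a last cut, then the next step $j$ has $s=o(|z_j|)$. The steps lying within mass $\eta|z_j|$ before some step $j$ have total mass at most $\eta M$. So this case is null. Otherwise, openness implies that the chain contains windows $[i,b]$ whose mass exceeds any standard multiple of $s$.

Call a cut of norm at least $2^j$ a \emph{$j$-ascent} if it is the first such cut after some cut of norm at most $2^{j-1}$. If there are $n_j$ of these, then $\sum_jn_j2^{j-1}\le M$, since the norm increases by at most $M$ in total. Let $B_j$ be the union of the windows $[a,c-1]$ of mass at most $(\omega+1)2^j$ for which $c$ is a $j$-ascent. The masses of the $B_j$ add up to at most $2(\omega+1)M$. Hence almost no step lies in infinitely many $B_j$.

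Suppose the claim fails for $i$ and $\omega$. Then the amplitudes of the windows $[i,b]$ also exceed any standard multiple of $s$. Take any of the infinitely many $j$ with $2^{j-1}\ge|x_i|+|z_i|$ and $2^j=O(s)$. The first cut $c>i$ of norm at least $2^j$ is a $j$-ascent, and $\mass{[i,c-1]}<\omega2^j$. So $i\in B_j$.
\end{proof}

Let $A$ be the set of steps of some chains that are open on the right and have type $(L,J)$. Assume that $A$ has positive measure. An \emph{$A$-family} is an internal family of disjoint windows inside these chains. By saturation, each $A$-family has a constant $K$ such that the mass of any member is at most $K$ times the norm at each of its cuts.

\begin{lem}\label{lem:cover}
For all $\delta,\omega$, there is an $A$-family of total mass at least $(\mu(A)-\delta)M$ whose members satisfy $\omega\amp W\le\mass W=o(M)$. Given another $A$-family, we can ensure that those of its members not contained in any such $W$ have total mass at most $\delta M$.
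\end{lem}
\begin{proof}
Take an internal set $A'\subseteq A$ of almost the same measure whose steps satisfy Lemma~\ref{lem:long}. Their chains have scale $o(M)$. From left to right, take the first unprocessed step $i\in A'$ and select the shortest window $[i,b]$ as in that lemma. By saturation, $|z_i|\le K|x_i|$ on $A'$ for some $K$. So the skipped steps $i$ have total mass at most $KM/\omega$.

A member of the given family that overlaps a selected $W$ without lying in it contains an endpoint of $W$. Its mass is then at most a constant times $\amp W$. Members that overlap no $W$ lie in the uncovered part of $A$. Both claims follow on increasing $\omega$ and $A'$.
\end{proof}

Put $p=\int_A\hat z_i\,d\mu(i)$ and $\Lambda=L\cap\ker\Delta$. The direction of a window in Lemma~\ref{lem:cover} is within a constant times $1/\omega$ of $\Lambda$. Hence $p\in\Lambda$.

\begin{lem}\label{lem:stages}
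There are finitely many $g_j\in\Lambda$, numbers $\alpha_j>0$ and $\rho_j\le|g_j|\le c_4$, and $A$-families $\mathcal S_j$ of mass $\Theta(M)$ such that $p=\sum_j\alpha_jg_j$ and the following holds. Each $V\in\mathcal S_j$ has an internally assigned power of two $\sigma(V)=\Theta(\mass V)$ such that $V$ reaches $\sigma(V)$ and is a $(g_j,\rho_j)$-stage at scale $\sigma(V)$.
\end{lem}
\begin{proof}
Say that a window $V$ has \emph{radius} $r$ if for all sufficiently small $\theta$, the set $Z_J(V)$ contains all $t\equiv_Lz(V)$ with $|t-\theta z(V)|\le\theta r$. Call $V$ \emph{$k$-regular} if it has radius $\mass V/k$, reaches $\mass V/k$, and has $\amp V\le k\mass V$. By \eqref{eq:IH}, Lemma~\ref{lem:sum}, and the definition of the type, every sufficiently large window inside a chain is $k$-regular for some $k$. If $W$ contains disjoint $k$-regular windows of total mass $m$, then $W$ has radius $m/(2k)$. To see this, contract the other pieces and share the error among the regular ones in proportion to their mass.

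Let $V_n(i)$ be the longest window around the cut $i$ that has mass at most $n|x_i|$ on either side of $i$ and all norms at least $|x_i|/n$. Let $R_k$ be the set of $i\in A$ such that for some $n\le k$, the window $V_n(i)$ contains step $i$ and is $k$-regular. These sets increase to almost all of $A$. Replace each by an internal subset, losing measure at most $1/k$. Let $m_k(W)$ be the mass of the steps of $R_k$ in $W$ that are further than $k\amp W$ from both ends. Their regular windows lie in $W$, and a disjoint subfamily covers half of that mass. So $W$ has radius $m_k(W)/(4k)$ whenever $m_k(W)>0$.

Fix $k_0$ with $\mu(R_{k_0})>0$. Given a small $\delta$, take $k$ with $\mu(A\setminus R_k)<\delta$ and apply Lemma~\ref{lem:cover} with $\omega$ much larger than $k/\delta$. Discard the windows with $m_k(W)<\mass W/2$. Their mass is at most a constant times $\delta M$. Each remaining $W$ has a radius of at least $\mass W/(8k)$. Taking the better of the radii from $k$ and $k_0$, the radii add up to at least $\beta M$, where $\beta>0$ does not depend on $\delta$.

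Sort these windows into finitely many internal classes by approximate direction and by approximate ratio of radius to mass. Ignore classes of mass $o(M)$, and let $\alpha_j$ be the measure of class $j$. As $\omega$ is large, we can choose $g_j\in\Lambda$ and $\rho_j$ with the following properties. For $W$ in class $j$, the ball of radius $2\rho_j\mass W$ around $\mass Wg_j$ lies within the radius of $W$ from $z(W)$. Moreover, $\sum_j\alpha_j\rho_j\ge\beta/8$, and $|p-\sum_j\alpha_jg_j|$ is at most a constant times $\delta$. For small $\delta$, we can thus move each $g_j$ within $\Lambda$ by at most $\rho_j$ to achieve $p=\sum_j\alpha_jg_j$.

Each window $W$ in these classes contains a regular window. By saturation, there is a $K$ such that all of them reach $\mass W/K$. Let $\sigma(W)$ be the largest power of two not exceeding this number. In each class, pass to an internal subfamily of positive measure on which the threshold for $\theta$ is uniform. Finally, multiply all $g_j$ by a small $\theta$ and all $\rho_j$ by $\theta/2$, and rescale the $\alpha_j$.
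\end{proof}

\begin{prop}\label{prop:open}
$(A,M,p)$ contracts.
\end{prop}
\begin{proof}
Take the families of Lemma~\ref{lem:stages}. By saturation, there is a $K$ with $\mass V,\amp V\le K\sigma(V)$ for all their members. Fix a large standard $N$. A \emph{block of kind $j$} and scale $\sigma$ is a window inside a chain that contains $N+2$ members of $\mathcal S_j$ of scale $\sigma$ and begins and ends with one of them.

If a window $W$ inside a chain contains no block of kind $j$, then the members of $\mathcal S_j$ in it have mass at most $2K(N+1)\amp W$. Apply Lemma~\ref{lem:cover} with small $\delta$ and large $\omega$. For each $j$, the covering windows that contain a block of kind $j$ then have mass $\Theta(M)$. By saturation, the scale of such a block is at least a fixed fraction of the mass of its window. Each window has mass $o(M)$. So for every sufficiently small standard $\tau>0$, there is an $A$-family of blocks in which the scales of those of kind $j$ add up to $\alpha_j\tau M+o(M)$.

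Apply Lemma~\ref{lem:cover} again. We can ensure that the uncovered mass of $A$ and the sum of the amplitudes of the covering windows are at most $\tau M$. We can also ensure that the scales of the blocks outside these windows add up to at most $\tau M/N$. Drop those blocks.

Cut each covering window at the start of its first block and at the end of its last block. Between two consecutive blocks, cut at the adjacent end of the block with the smaller scale. Now each block of scale $\sigma$ lies in its own window $P$, whose endpoints have norm at most $K\sigma$. Thus $z(P)$ is within a constant times $\sigma$ of $\ns\Lambda$. By Lemma~\ref{lem:steer}, the set $Z(P)$ contains all $t\equiv_\Lambda z(P)$ with
\[ |t-N\sigma g_j|\le(N\rho_j-C_4)\sigma. \]
At most two pieces of each covering window remain. Shorten them by Lemma~\ref{lem:amp}. They keep their endpoints, so their deletions lie in $\D(\Lambda)$.

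Add everything up by \ref{d3} and \ref{d4}, using $\sum_j\alpha_jg_j=p$. There are $c,C>0$, independent of $N$ and $\tau$, such that every $v\in\D(\Lambda)$ with
\[ |v-(1-N\tau)Mp|\le(cN-C)\tau M \]
is a deletion in $A$. Choose $N\ge2C/c$ and put $\theta=N\tau$.
\end{proof}

\subsection{Finite steps and the whole run}

\begin{prop}\label{prop:finite}
Let $A$ be the set of finite steps and $p=\int_A\hat z_i\,d\mu(i)$. If $p\ne0$, then $(A,M,p)$ contracts.
\end{prop}
\begin{proof}
Regard a pair $e=(x,z_e)$ of standard vectors as an edge from $x$ to $x+\Delta z_e$. Let $f(e)$ be the standard part of the number of steps with these data and trivial label, divided by $M$. Then $p=\sum_ef(e)z_e$. Only $o(M)$ steps have a non-trivial label, and at most $M/k$ have mass above $k$. Hence $f$ is a summable circulation on a countable graph.

Such a circulation is a positive combination of all simple cycles in its support. Indeed, subtract a small multiple of each cycle, and then, in turn, the largest possible multiple. The rest is a summable circulation without cycles. It is zero, because the set of vertices reachable from the head of an edge has no outflow and thus no inflow. Let $L$ be the span of the vectors of these cycles. Then $p$ is interior, in $L$, to the cone generated by finitely many of them.

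Given $\delta$, choose a finite set $S$ of edges in the support that contains these finitely many cycles and accounts for all but $\delta$ of $|p|$. Choose a finite $S'\supseteq S$ in the support with $\sum_{e\notin S'}f(e)<\eta$. The run has at most $2\eta M$ maximal stretches of trivially labeled $S'$-edges. Subdivide them so that each source of an edge in $S'$ begins some stretch.

Traverse each stretch. On meeting the source of an edge in $S$, cut out everything up to its last visit in the stretch. At most $|S|$ steps from $S$ survive per stretch. For small $\eta$, the deleted vector is thus within $2\delta M$ of $Mp$. It is a sum of simple cycles in $S'$, and these can be reinserted any number of times. Reinsert $o(M)$ of them to make the deletion lie in $\D(L)$. If $\delta$ is small compared with $\theta$, inserting the cycles chosen at the start yields every required deletion.
\end{proof}

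\begin{proof}[Proof of Theorem~\ref{thm:nets}]
Up to a null set, the steps fall into the following \emph{parts}:
\begin{itemize}
\item the set of finite steps;
\item for each type, the steps of the chains open on the right;
\item for each type, the steps of the chains open only on the left;
\item for each chain closed on both sides, its set of steps;
\item each clean heavy step.
\end{itemize}
There are countably many parts of the first three kinds, and we ignore the null ones. For $d=0$, only the first and last kinds occur. Every part contracts. For a heavy step, this is tameness of $F$: the vectors $z_i^\pm$ are $o(|z_i|)$ and so stay unchanged. For the other parts, use Propositions~\ref{prop:closed}, \ref{prop:open}, and~\ref{prop:finite}. Normalize each triple $(E,s,p)$ to $|p|=1$, so that $s$ is essentially the mass of the part. For a step $i$, let $p(i)$ be this unit vector and $\varepsilon(i)\le1$ the supremum of the valid constants for its part.

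Let $L$ be the sum of those spaces $\hull{p(i)}$ that occur with positive measure. Choose such spaces $L_1,\dots,L_r$ with sum $L$. Choose $\varepsilon_0,\beta>0$ such that each set
\[ B_j=\{i\mid\hull{p(i)}=L_j,\ \varepsilon(i)>\varepsilon_0\} \]
has measure at least $\beta$. Fix a small $\eta$, and take $\varepsilon<\min(\eta,\varepsilon_0)$ with $\mu\{i\mid\varepsilon(i)\le\varepsilon\}<\eta$. Given $\theta<\varepsilon$, we contract a part by the factor $\theta$ if $\varepsilon(i)>\varepsilon$, and by $\min(\theta,\varepsilon(i)/2)$ otherwise.

This has to be done internally. Put $\delta=\eta\theta$. Losing measure at most $\delta$, keep finitely many parts of the first three kinds and an internal set of steps of the last two. We may assume that this set splits into finitely many internal classes, on each of which $\hull{p(i)}$ and membership in $B_j$ are constant, while $p(i)$ and the factor vary by at most $\delta$.

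For a kept step $i$ of a closed chain, take the longest window around it whose inner cuts have norm at least $r_i/n$ and whose mass on either side of $i$ is at most $nr_i$. These windows exhaust the part as $n$ grows. By saturation, there is one $n$ for which they all have more than $1-\delta$ of the mass of their part and support the required deletions. Two of them overlap exactly when they lie in the same part. A maximal disjoint subfamily therefore covers all but a fraction $2\delta$ of the kept steps of closed chains.

Now add the deletions, using \ref{d4} for the parts from each $B_j$ and \ref{d3} for the others. By \ref{d1}, we obtain all $v\in\D(L)$ in a ball of radius $c\theta M$, where $c>0$ depends only on $\beta$, $\varepsilon_0$, and the $L_j$. Its center is within a constant times $\eta\theta M$ of $(1-\theta)z$. For small $\eta$, the ball contains all $v\in\D(L)$ with $|v-(1-\theta)z|\le\varepsilon\theta M$. Letting $\theta$ tend to $0$ also shows $\hat z\in L$, and thus $\hull{\hat z}\subseteq L$.
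\end{proof}

\section{Language classes}\label{sec:classes}

Call a language $K\subseteq Y^*$ \emph{tame} if the family $\{(\pi_X(u),\Psi(u))\mid u\in K\}$ is tame for every $X\subseteq Y$. By Lemma~\ref{lem:closure}, tame languages are closed under intersection with $\Psi^{-1}(S)$ for semilinear $S$. They are also closed under morphisms: take as labels those letters whose image contains a letter of $X$. Hence $\SLI$ preserves tameness. Below, we encode control states by additional counters that hold one token in total.

\begin{prop}\label{prop:prio}
The languages in $\Prio$ are tame.
\end{prop}
\begin{proof}
We may assume that edges of positive level change no counter. We construct tame nets $F_0,\dots,F_k$, where $F_\ell$ acts on the states and on the counters above $\ell$. Its runs describe the computations that use edges of level at most $\ell$ and have the counters $1,\dots,\ell$ zero at both ends. The labels record the letters in $X$, and further coordinates record the Parikh image.

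The net $F_0$ is finite. The transitions of $F_{\ell+1}$ are the edges of level $\ell+1$ together with the runs of $F_\ell$ in which counter $\ell+1$ is zero at both ends. Such a run from $x$ to $y$ becomes a transition with $z^-=x$ and $z^+=y$. This is sound because the run stays valid when we add to the untested counters. Theorem~\ref{thm:nets} and Lemma~\ref{lem:closure} show that $F_{\ell+1}$ is tame. The accepting computations are obtained from $\Run(F_k)$.
\end{proof}

\begin{prop}\label{prop:index}
The languages in $\fiCF\sqcap\Petri$ are tame.
\end{prop}
\begin{proof}
Fix a Petri net and a language $K\in\CF_k$ over its transitions. It suffices to show that the family of all $(\pi_X(u),(x,y,\Psi(u)))$, where $u\in K$ leads from $x$ to $y$, is tame. For $k=0$, apply Theorem~\ref{thm:nets} to a finite net.

For the induction step, use \ref{z4} and a linear grammar with productions $A\to aBb$ and productions erasing a nonterminal. Here $a$ and $b$ stand for languages of smaller index. As in~\cite{AG11,Z17}, we simulate the right-hand factors backwards on a second copy of the counters. A word for $a$ from $x$ to $y$ and a word for $b$ from $x'$ to $y'$ give a transition from $(x,y',A)$ to $(y,x',B)$. Its label is the pair of their labels, where pairs multiply by $(u,v)(u',v')=(uu',v'v)$. By induction this net is tame. The derivations correspond to its runs from $(x,y,S)$ to some $(m,m,A)$ with $A$ erasable. Apply Theorem~\ref{thm:nets} and Lemma~\ref{lem:closure}.
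\end{proof}

\begin{prop}\label{prop:alg}
If $\mathcal C$ is a full trio of tame languages, then the languages in $\Alg(\mathcal C)$ are tame.
\end{prop}
\begin{proof}
Fix a grammar and a set $X$ of terminals. Split each nonterminal into a \emph{visible} version, which derives its words that contain a letter of $X$, and a \emph{silent} version, which derives the others. Split the productions of visible nonterminals into two sorts. In a \emph{unary} production, each right-hand side has one visible nonterminal and no letter of $X$. In a \emph{proper} one, each has a letter of $X$ or at least two visible nonterminals. As $\mathcal C$ is a full trio, all right-hand side languages are still tame.

Build a net with a counter for each nonterminal. Applying a production consumes a token for its left-hand side, produces tokens for the silent nonterminals of the chosen word, and records the Parikh image of its terminals. A unary production also produces its visible nonterminal. A proper production has the label $v\$$, where $v$ is the chosen word restricted to $X$ and the visible nonterminals. Other productions have the empty label. For each visible $B$, add a transition labeled $[B]$ that produces a token for $B$. This net is tame.

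Keep the runs from $0$ to $0$ with a label $[B_1]v_1\$\cdots[B_m]v_m\$$ such that the rules $B_i\to v_i$ form a leftmost derivation of some $w\in X^+$ from the start symbol. These runs describe exactly the derivation trees whose yield projects to $w$. Such a label has length at most a constant times $|w|$, so we may relabel it by $w$. For the empty word, take the unlabeled runs from one token for the silent start symbol to $0$. Theorem~\ref{thm:nets} and Lemma~\ref{lem:closure} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:H}]
By the three propositions, all languages in $\mathsf H$ are tame. Apply Lemma~\ref{lem:linear} with $A=0$ and $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prio} and Corollary~\ref{cor:prio}]
For states $p,q$, add loops that load the counters before entering $p$ and unload them after leaving $q$. The accepting sequences of edges form a language in $\Prio$. Apply Theorem~\ref{thm:H}, with $X$ consisting of the new loops and the edges that read input. This proves the theorem. The complexity bounds follow by guessing a run and storing its counters in binary.

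Suppose a machine accepts $D_2^*$, reading at most one letter per edge. For each of the $2^n$ words of $n$ opening brackets, choose a run of linear length on that word followed by its matching closing brackets. Only polynomially many configurations occur after $n$ letters. For large $n$, two of these runs meet there, and the machine accepts a mismatched word. Finally, $D_2^*\in\VA(\B*\B)\subseteq\VA(\SC)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Each of (2) and (3) makes all languages recursive and so implies (4). By \ref{z1}, (4) implies (1).

Assume (1). By \ref{z2} and \ref{z3}, we have $\VA(\M\Gamma)\subseteq\VA(\SC)\subseteq\mathsf H$. The accepting sequences of edges of a valence automaton are themselves accepted over the same monoid. Theorem~\ref{thm:H}, with $X$ the edges that read input, gives (2). It gives linear time over every monoid in $\SC$ as well.

For (3), we implement each monoid in $\SC$ by one pushdown and a fixed number of integer registers. The monoid $\B^n$ uses $n$ registers, and a direct factor $\Z$ adds one. In a free product with $\B$, the generator $a$ saves the registers on the pushdown, pushes a separator, and clears them. The generator $\bar a$ checks that the registers are zero and that this separator is on top, and then restores the saved values. On a run of linear length, the registers have logarithmically many bits. So the language is accepted in polynomial time by a nondeterministic pushdown automaton with a logarithmic work tape. Such languages are in $\LOGCFL$~\cite{Sud78}.
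\end{proof}

\section{Conclusion}

For all mechanisms proved decidable in~\cite{Z17}, a fixed automaton needs only linearly many silent steps. Two questions remain. First, our proof does not compute the constant, and so gives no new algorithm for emptiness. Second, we have not settled the graphs without induced $\mathsf{C4}$ and $\mathsf{P4}$ that fail to be PPN-free. These include pushdown Petri nets of unbounded index. Extending Theorem~\ref{thm:gap} to them by our method would require a version of Theorem~\ref{thm:nets} for derivation trees in place of sequences.

\end{document}
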